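\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\one{{\mathbf 1}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\eps{\varepsilon}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Coarsening in the asymmetric zero-range process]{The coarsening law for the totally asymmetric\\ condensing zero-range process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $t^{1/2}$ coarsening law for the totally asymmetric zero-range process on $\Z$ with rates $1+b/k$, for every $b>2$ and every supercritical density. Starting from i.i.d.\ occupation variables, the mass in excess of the critical density is carried at time $t$ by clusters of size of order $\sqrt t$. The upper and lower bounds match, with no logarithmic correction. The law of the process approaches the critical product measure, with relative entropy per site $t^{-1/2}$ up to logarithms. The proof follows the conditional law of a single site given its past departures.
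\end{abstract}

\maketitle

\section{Introduction}

In a zero-range process \cite{Spitzer}, each site of a graph ejects a particle at a rate $g(k)$ determined by its own occupation $k$. For the decreasing rates $g(k)=1+b/k$ with $b>2$ \cite{DGC,Evans}, the densities of the homogeneous product equilibria are bounded by a critical value $\rho_c$. In a large finite system at equilibrium with density $\rho>\rho_c$, the bulk is critical and the remaining particles occupy one site \cite{JMP,GSS,AL}. The slow motion of this condensate is described in \cite{BL,Landim,Seo,AGL}.

A homogeneous initial state is far from this picture. The excess particles first gather in many small clusters, which then trade mass through the bulk. Some clusters disappear and the survivors grow. Gro\ss kinsky, Sch\"utz and Spohn \cite{GSS} and Godr\`eche \cite{Godreche} predicted, from heuristic arguments and simulations, that this coarsening follows a power law. In one dimension the typical cluster size at time $t$ should be $t^{1/2}$ when particles jump only to the right, and $t^{1/3}$ when jumps are symmetric.

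Rigorous work has concentrated on two simpler settings. On a fixed finite graph with $N\to\infty$ particles, Armend\'ariz, Beltr\'an, Cuesta and Jara \cite{ABCJ} obtained a fluid limit on the time scale $N$. Beltr\'an, Jara and Landim \cite{BJL} obtained an absorbed diffusion on the time scale $N^2$, a result corrected and extended in \cite{BCL}. In these works the number of clusters is bounded and the bulk has no spatial extent. On the complete graph the evolution closes into a mean-field equation \cite{GJ}, whose long-time behaviour is studied in \cite{Schlichting}. On the lattice, the hydrodynamic results of \cite{Stamatakis,LS} do not resolve cluster sizes. To our knowledge, the predicted law for the driven lattice model has remained open. The process is neither attractive nor reversible, and the critical measure has no exponential moments, nor a variance when $b\le3$.

In this paper we prove the law for the totally asymmetric process on $\Z$. For all $b>2$ and $\rho>\rho_c$, all but an arbitrarily small part of the excess mass lies at time $t$ on sites holding between $a\sqrt t$ and $A\sqrt t$ particles, with $a$ and $A$ independent of $t$.

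We view a site as a queue, and study the conditional law of its occupation given its past departures. In equilibrium this is the critical law, by Burke's theorem \cite{Burke}. Out of equilibrium, its relative entropy is a Lyapunov function, because the input and the output of a site have the same distribution. We show that the dissipation of this entropy controls the distance to a local equilibrium, and that the entropy stored in the local equilibrium is carried downstream and absorbed by clusters. This determines the cluster size up to logarithms. The resulting estimates are strong enough to compute moments of the cluster sizes, and the moments remove the logarithms.

Several ingredients have precedents. The entropy monotonicity of queues is studied in \cite{PG}, and filtering is used for related information-theoretic questions in \cite{SV}. Bounding coarsening rates through dissipation goes back to \cite{KO}. The pairing of the entropy balance with the height function in \S~\ref{decay} is in the spirit of the div--curl lemma \cite{Tartar}. The effective interaction between neighbouring clusters was proposed in \cite{GSS}. We justify it by a mass balance, which is the totally asymmetric form of the trace process computation in \cite{BJL,ABCJ}.

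The paper has the following structure. In \S~\ref{setup} we define the model and state our main result, Theorem~\ref{main}, and the entropy bound, Theorem~\ref{entropy}. In \S~\ref{filter} we derive the entropy balance for the conditional law. Theorem~\ref{entropy} is proved in \S~\ref{decay}, and Theorem~\ref{main} in \S~\ref{clusters}. Two deterministic lemmas are proved in \S~\ref{static}.

\section{Setup and results}\label{setup}

\subsection{The zero-range process}
Let $\N_0=\{0,1,\dots\}$. Fix $b>2$ and a function $g$ on $\N_0$ such that
\begin{equation}\label{rates}
g(0)=0,\qquad g(1)\ge g(2)\ge\cdots,\qquad g(k)=1+\frac bk+O(k^{-2}).
\end{equation}
For $k\ge1$, $g(k)-1$ then lies between two positive multiples of $1/k$.

Attach to the sites of $\Z$ independent unit Poisson processes on $\R_+\times[0,g(1)]$, called clocks, independent of the initial configuration $\eta_0\in\N_0^\Z$. At an atom $(t,z)$ of the clock at $x$, a particle moves from $x$ to $x+1$ if $z\le g(\eta_{t-}(x))$. Since the rates are bounded, this defines a process $(\eta_t,\,t\ge0)$. If $J_t(x)$ counts the jumps out of $x$ up to time $t$, then
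\begin{equation}\label{cons}
\eta_t(x)=\eta_0(x)+J_t(x-1)-J_t(x).
\end{equation}
The critical measure is the product measure with marginal
\[
\nu(k)=\frac{\nu(0)}{g(1)\cdots g(k)}\asymp(1+k)^{-b},
\]
and the critical density is $\rho_c=\sum_kk\nu(k)<\infty$.

We assume that $\eta_0$ is stationary and ergodic under translations, with finite density $\rho=E\eta_0(0)>\rho_c$. We also assume that, for some $\rho'>\rho_c$,
\begin{equation}\label{init}
\zeta(x):=\sup_{n\ge0}\sum_{x-n<y\le x}\big(\rho'-\eta_0(y)\big)\quad\text{has finite mean.}
\end{equation}
This holds for every i.i.d.\ configuration with finite mean $\rho>\rho_c$. Indeed, for $\rho'<\rho$ the summands are bounded above and have negative mean, so $\zeta(x)$ has an exponential tail. By \eqref{cons}, $E\eta_t(0)=\rho$ for all $t$.

\subsection{The coarsening law}
We write $E[Y;B]$ for $E[Y\one_B]$.

\begin{theorem}\label{main}
Under these assumptions there is a constant $C$ such that, for all $0<a\le1\le A$,
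\begin{align}
\limsup_{t\to\infty}\Big|E\big[\eta_t(0);\,\eta_t(0)\le a\sqrt t\,\big]-\rho_c\Big|&\le Ca^{1/2},\label{lower}\\
\limsup_{t\to\infty}E\big[\eta_t(0);\,\eta_t(0)>A\sqrt t\,\big]&\le CA^{-1/3}.\label{upper}
\end{align}
\end{theorem}

By the ergodic theorem, these expectations are almost sure spatial averages. Thus the sites with $o(\sqrt t)$ particles carry the critical density, and the excess $\rho-\rho_c$ is carried by sites with order $\sqrt t$ particles. In particular, for small fixed $a$, the density of sites holding more than $a\sqrt t$ particles is of order $t^{-1/2}$, and their mean occupation is of order $t^{1/2}$.

Our second result describes the bulk.

\begin{theorem}\label{entropy}
There is a constant $C$ such that, for $t\ge2$ and $n\ge1$, the relative entropy of the law of $(\eta_t(1),\dots,\eta_t(n))$ with respect to $\nu^{\otimes n}$ is at most $Cn\,t^{-1/2}\log^3t$.
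\end{theorem}

\begin{remark}\rm
On windows of length $o(\sqrt t/\log^3t)$, the configuration is therefore close to the critical measure in total variation. The power of $t$ in Theorem~\ref{entropy} is optimal, since Theorem~\ref{main} forces the one-site entropy to be at least $c\,t^{-1/2}\log t$ for large $t$. We do not claim that the powers of $a$ and $A$ are optimal, nor that the rescaled size distribution converges. Total asymmetry is essential to our argument.
\end{remark}

\subsection{Notation}
The constants $c,C>0$ depend only on $g$ and the law of $\eta_0$, unless stated otherwise. We fix $\delta$ and $\gamma$ with
\begin{equation}\label{exps}
\frac{b-2}{b-1}<\delta<\min(1,b-2),\qquad \frac{1-\delta}2<\gamma<\frac1{2(b-1)},
\end{equation}
which is possible because $b>2$. For a function $f$ on $\N_0$, put $f^+(k)=f(k+1)$, $\nabla f=f^+-f$ and $\nu[f]=\sum_k\nu(k)f(k)$. Inside brackets, $k$ denotes the identity function. We often use
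\begin{equation}\label{ibp}
\nu[gf]=\nu[f^+],\qquad\text{that is,}\qquad\nu[(g-1)f]=\nu[\nabla f].
\end{equation}
For $p,q\ge0$, with $0\log0=0$, let
\[
\Lambda(p|q)=p\log\frac pq-p+q\ge(\sqrt p-\sqrt q)^2,\qquad\Lambda(p)=\Lambda(p|1),\qquad\Lambda_*(p)=p-1-\log p.
\]
To a probability $\pi$ on $\N_0$ with finite mean we associate
\begin{equation}\label{assoc}
u=\frac\pi\nu,\qquad\psi=\sqrt u,\qquad\lambda=\pi[g]=\nu[u^+],\qquad\theta=\lambda-1,\qquad S=\nu[\Lambda(u)].
\end{equation}
Note that $\nu[(\psi-1)^2]\le S$, $\log u(k)\le C\log(k+2)$ and $c\theta^2\le\Lambda(\lambda)\le C\theta^2$. Finally, a process $Y$ has \emph{drift} $y$ if $Y_t-\int_0^ty_s\,ds$ is a martingale.

\section{The filter}\label{filter}

\subsection{The filtering equation}
Let $X_t=\eta_t(0)$, and let $\cG^x_t$ be generated by $\eta_0$ and $(J_s(x),\,s\le t)$. Define
\[
\pi_t(k)=P(X_t=k\,|\,\cG^0_t),\qquad\lambda^-_t=E[g(\eta_t(-1))\,|\,\cG^{-1}_t],\qquad\alpha_t(k)=E[\lambda^-_t\,|\,X_t=k,\cG^0_t].
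\]
We apply the notation \eqref{assoc} to $\pi_t$, usually omit the time, and put $h(t)=ES_t$. Since $\pi_0$ is a point mass at $\eta_0(0)$, $h(0)$ is finite. The $\cG^0$-intensity of $J(0)$ is $\lambda$, and $\lambda^-$ is the translate of $\lambda$ to the site $-1$.

The process $X$ is adapted to $\cH_t=\cG^{-1}_t\vee\cG^0_t$. Now $J(0)$ is a function of $\eta_0$, $J(-1)$ and the clock at $0$, and this clock does not affect the negative sites. Hence the $\cH$-intensities of $J(-1)$ and $J(0)$ are $\lambda^-$ and $g(X)$. The filtering equation for point process observations \cite[Chapter~IV]{Bremaud}, applied to $\one_{\{X_t=k\}}$, reads as follows. Between the jumps of $J(0)$,
\[
\dot\pi(k)=\alpha(k-1)\pi(k-1)-\big(\alpha(k)+g(k)-\lambda\big)\pi(k),
\]
and at each jump $\pi(k)$ is replaced by $g(k+1)\pi(k+1)/\lambda$. With $v=\alpha u$, this becomes
\begin{equation}\label{feq}
\dot u(k)=g(k)v(k-1)-v(k)-(g(k)-\lambda)u(k),\qquad u\to u^+/\lambda\ \text{ at jumps.}
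\end{equation}

\subsection{Entropy balance}
Define
\[
d=\Lambda(v|u^+),\qquad D=\nu[d],\qquad\Gamma=u\Lambda(\alpha)+\theta u-u^+\log\lambda.
\]

\begin{lemma}\label{drift}
For a fixed bounded function $w\ge0$, the process $\nu[w\Lambda(u)]$ has drift
\begin{equation}\label{dr1}
\nu[w(\Gamma-d)]+\nu[\nabla w\,(v-u^+)\log u^+].
\end{equation}
Suppose instead that $w$ is $\cG^0$-adapted, has derivative $\dot w$ between the jumps of $J(0)$, and is replaced by $w^+$ at each jump. Assume that $w$ and $\dot w$ are bounded on compact time intervals. Then the drift is \eqref{dr1} plus
\begin{equation}\label{dr2}
\nu[\dot w\Lambda(u)]+\lambda\,\nu[\nabla w\,\Lambda(u^+/\lambda)].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{feq} and \eqref{ibp}, the evolution between jumps contributes
\[
\nu[w\dot u\log u]=\nu[w^+(v-u^+)\log u^+]-\nu[w(v-\lambda u)\log u].
\]
For fixed $w$, the jumps contribute $\lambda\nu[w(\Lambda(u^+/\lambda)-\Lambda(u))]$. The sum is
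\[
\nu[\nabla w\,(v-u^+)\log u^+]+\nu\big[w\big(v\log(u^+/u)-u^+\log\lambda-u^++\lambda u\big)\big].
\]
Since $v\log(u^+/u)=u\Lambda(\alpha)-d+u^+-u$, this is \eqref{dr1}. The evolution of $w$ adds \eqref{dr2}.

To justify the computation where $u$ vanishes, apply it to $\Lambda(u+z)$ and let $z\downarrow0$. Every term is dominated by $C(\pi+\nu)[\log(k+2)]$, except the negative part of $\nu[w^+v\log(u^++z)]$. That part converges monotonically, and the choice $w=1$ shows that its limit is integrable.
\end{proof}

\begin{lemma}\label{balance}
For $t\le t'$,
\[
h(t')+\int_t^{t'}E\big[D+\Lambda(\lambda^-|\alpha(X))\big]\,ds=h(t).
\]
\end{lemma}

\begin{proof}
Take $w=1$ and note that $\nu[\Gamma]=\pi[\Lambda(\alpha)]-\Lambda(\lambda)$. By translation invariance and the definition of $\alpha$,
\[
E\Lambda(\lambda)=E\Lambda(\lambda^-)=E\Lambda(\alpha(X))+E\Lambda(\lambda^-|\alpha(X)).\qedhere
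\]
\end{proof}

\subsection{Distance to local equilibrium}
For real $m\ge1$, let
\[
\omega_m(k)=(1+k/m)^{-2},\qquad w_m(k)=(1+k)^2\omega_m(k),\qquad\sigma_m=\nu[w_m].
\]
The weight $w_m$ is nondecreasing in $m$, and $w_1=1$. Since $w_m\le\min((1+k)^2,m^2)$, we have $\sigma_m\le Cm^{1-\delta}$. Define
\[
F_m=\nu\big[w_m(\psi^+-\sqrt\lambda\,\psi)^2\big],\qquad e_m=\min(\sigma_m\theta^2,|\theta|).
\]
The quantity $F_m$ vanishes when $\pi(k)$ is proportional to $\lambda^k\nu(k)$, and $e_m$ accounts for the entropy of such a local equilibrium. We postpone the proof of the next lemma to \S~\ref{static}. Part (iii) expresses that there is no equilibrium with $\lambda>1$.

\begin{lemma}\label{hardy}
For every probability $\pi$ with finite mean and every $m\ge1$:
\begin{itemize}
\item[(i)] $\theta^2\pi[w_m]+\nu[\omega_m(\psi-\psi(0))^2]\le C(F_m+\psi(0)^2e_m)$;
\item[(ii)] $S\le C\log(2m)\,\big(F_m+e_m+\pi[1+k]/m\big)$;
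\item[(iii)] if $\theta m\ge1$, then $\theta^{b-1}\le CF_m$ and $(\psi(0)-1)^2\le C(F_m+\theta^{1+\delta})$.
\end{itemize}
\end{lemma}

To bound $F_m$ by the dissipation we need three pointwise estimates.

\begin{lemma}
At every $k\in\N_0$,
\begin{align}
\Gamma&\ge\tfrac12(\psi^+-\sqrt\lambda\,\psi)^2-Cd-C|\theta|\psi\sqrt d,\label{pw1}\\
|v-u^+|\,|\log u^+|&\le C\log(k+2)\big(d+\sqrt d\,|\psi^+-1|\big),\label{pw2}\\
|v-u^+|\,|\log u^+|&\le d+C\log(k+2)(1+u+u^+).\label{pw3}
\end{align}
\end{lemma}

\begin{proof}
Recall that $\alpha,\lambda\le g(1)$. If $u^+\ge4g(1)u$, then $\Gamma\ge-Cu^+$ and $(\psi^+-\sqrt\lambda\psi)^2\le u^+\le4d$, so \eqref{pw1} holds. Otherwise put $z=u^+/u$, so that
\[
\Gamma=u\big(\Lambda(z|\lambda)+\Lambda(\alpha)-\Lambda(z)\big).
\]
On bounded sets, the derivative of $y\mapsto\Lambda(y^2)$ is $O(|y-1|)$. Hence, with $j=|\sqrt\alpha-\sqrt z|$,
\[
|\Lambda(\alpha)-\Lambda(z)|\le Cj\big(j+|\sqrt z-\sqrt\lambda|+|\theta|\big).
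\]
Since $uj^2\le d$, \eqref{pw1} follows.

Next, when $u^+\le1$,
\begin{equation}\label{pw4}
v|\log u^+|\le d+v+v\log(1/v).
\end{equation}
Together with $\log u^+\le C\log(k+2)$, this gives \eqref{pw3}.

For \eqref{pw2}, let $\xi=|\sqrt v-\psi^+|\le\sqrt d$. We have $|v-u^+|\le\xi^2+2\xi\psi^+$ and $\psi^+|\log u^+|\le C\log(k+2)|\psi^+-1|$. This settles the case $u^+\ge1/4$. It also settles the case $v\le4u^+$, where $\xi\le\psi^+$. In the remaining case $|\psi^+-1|\ge1/2$ and $v\le4\xi^2\le4v$, so \eqref{pw4} gives $\xi^2|\log u^+|\le C(d+\xi)$.
\end{proof}

\begin{proposition}\label{fisher}
For $m\ge1$ and $t\le t'$,
\[
\int_t^{t'}EF_m\,ds\le Cm^2\log^2(2m)\,h(t)+C\log(2m)\Big(h(t)\int_t^{t'}\big(m^2Ee_m+\sigma_mh\big)\,ds\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
We use Lemma~\ref{drift} with $w=w_m$. By Lemma~\ref{hardy}(i) and $\psi(0)\le C$,
\[
|\theta|\,\nu[w\psi\sqrt d]\le Cm\sqrt D\,(F_m+e_m)^{1/2}.
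\]
Moreover, $|\nabla w|\log(k+2)\le C\log(2m)\,w/(1+k)$, and $w^2/(1+k)^2\le\min(w,m^2\omega_m)$. Write $\psi^+-1=(\psi^+-\psi(0))+(\psi(0)-1)$ and use Lemma~\ref{hardy}(i) again:
\[
\nu\Big[\frac{w^2}{(1+k)^2}(\psi^+-1)^2\Big]\le Cm^2(F_m+e_m)+C\sigma_mS.
\]
By \eqref{pw1}, \eqref{pw2} and Young's inequality, the drift of $\nu[w\Lambda(u)]$ is therefore at least
\[
\tfrac14F_m-Cm^2\log^2(2m)D-C\log(2m)\sqrt D\,(m^2e_m+\sigma_mS)^{1/2}.
\]
Integrate, and use $0\le\nu[w\Lambda(u)]\le m^2S$, Lemma~\ref{balance} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Decay of the entropy}\label{decay}

In view of Lemma~\ref{hardy}(ii) and Proposition~\ref{fisher}, the remaining task is to control $e_m$. Define
\[
\cE(t)=\int_0^tE\big[e_{\sqrt{1+t}}(s)\big]\,ds,\qquad\cA(t)=1+\sup_{s\le t}\Big\{\sqrt{1+s}\,h(s)+\frac{\cE(s)}{\sqrt{1+s}}\Big\}.
\]
Clearly $\cA(t)$ is finite. In this section $L=\log(2+t)$. Call an interval $[s_1,s_2]$ \emph{short} if $1+s_2\le2(1+s_1)$, so that $[0,t]$ is a union of at most $CL$ short intervals. On a short interval contained in $[0,t]$, Lemma~\ref{balance} and Proposition~\ref{fisher} give
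\begin{equation}\label{short}
\int_{s_1}^{s_2}\sqrt{1+s}\,ED\,ds\le C\cA(t),\qquad\int_{s_1}^{s_2}EF_m\,ds\le CL^2m\cA(t)\quad\text{for }1\le m\le\sqrt{1+s_2}.
\end{equation}

\subsection{Low heights}
Define the heights $H_t=J_t(0)-t+\zeta(0)$ and $H^-_t=J_t(-1)-t+\zeta(-1)$. Since $\zeta(0)\ge\zeta(-1)+\rho'-\eta_0(0)$, \eqref{cons} yields
\begin{equation}\label{slope}
H^-\le H+X-\rho'.
\end{equation}
The height thus increases along the bulk, whose density is below $\rho'$. If entropy is weighted by a decreasing function of the height, it loses weight as it travels downstream. The following inequality, proved in \S~\ref{static}, makes this quantitative.

\begin{lemma}\label{flux}
Let $q:\N_0\to\R_+$ satisfy $q(0)=0$, with $\nabla q$ nonincreasing and $e^{-2k/G}\le\nabla q(k)\le1$. For a probability $\pi$ with finite mean, put
\[
B=-\nu[(g-1)\Lambda(u)]+\pi[gq]\log\lambda-\theta\pi[q]-\theta\nu[\nabla q].
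\]
For each $\kappa>0$ there are $G_0$ and $C$, depending only on $g$ and $\kappa$, such that for $G\ge G_0$ and $M\in\{1,2,4,\dots\}$,
\[
B\le(\rho_c+\kappa)\Lambda(\lambda)+C\log(2M)\Big(\frac SM+\sum_{m=1,2,4,\dots,M}\frac{F_m}m\Big)+\frac C{G^2}+\frac C{M^2}.
\]
\end{lemma}

\begin{proposition}\label{low}
There is $G_0$ with the following property. If $G$ is a nondecreasing $C^1$ function and $G(s)\ge\max(G_0,\sqrt{1+s})$, then
\[
\int_0^tE[\theta^2;\,H\le G]\,ds\le C\cA(t)\Big(G(0)+\int_0^t\frac{G'(s)}{\sqrt{1+s}}\,ds+L^5\Big).
\]
\end{proposition}

\begin{proof}
Let $\phi(y)=\sqrt{G^2+y^2}-y$. This function is positive, decreasing and convex, and
\begin{equation}\label{phi}
|\phi'|\le2,\qquad\phi''\le2|\phi'|/G,\qquad\partial_s\phi\le G'.
\end{equation}
Put $w(k)=\phi(H+k-\rho')$, $p=-\nabla w$ and $q=(w(0)-w)/p(0)$. Since $H_s\ge-s$, the second part of Lemma~\ref{drift} applies to $w$. By \eqref{phi}, $q$ is as in Lemma~\ref{flux}, and
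\[
\dot w\le p+G'+C/G,\qquad|\nabla p|\le C/G,\qquad w(0)-\phi(H)\ge\rho'e^{-2\rho'/G}p(0).
\]
Also $p(0)\le2$, and $p(0)\ge c$ when $H\le G$.

We evaluate the terms of the drift of $\nu[w\Lambda(u)]$. First,
\[
\nu[w\Gamma]=\pi[w\Lambda(\alpha)]-w(0)\Lambda(\lambda)+p(0)\,\nu[q(u^+\log\lambda-\theta u)].
\]
Second, since $\lambda\Lambda(u^+/\lambda)=\Lambda(u^+)-u^+\log\lambda+\theta$,
\[
\nu[p\Lambda(u)]-\lambda\nu[p\Lambda(u^+/\lambda)]=\nu[p(\Lambda(u)-\Lambda(u^+))]+\nu[pu^+]\log\lambda-\theta\nu[p].
\]
We have $p(k)-g(k)p(k-1)=-(g(k)-1)p(0)+O(1/G)$, uniformly in $k$. By \eqref{ibp}, the first term on the right is thus $-p(0)\nu[(g-1)\Lambda(u)]+O(S/G)$. Moreover $p=p(0)\nabla q$ and $\nu[q^+u^+]=\pi[gq]$. Dropping $-\nu[wd]$, we find that the drift is at most
\begin{equation}\label{dc}
\pi[w\Lambda(\alpha)]-w(0)\Lambda(\lambda)+p(0)B+C(G'+1/G)S+2\nu\big[|v-u^+|\,|\log u^+|\big].
\end{equation}
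By Jensen's inequality, \eqref{slope} and translation invariance,
\[
E\pi[w\Lambda(\alpha)]\le E[w(X)\Lambda(\lambda^-)]\le E[\phi(H^-)\Lambda(\lambda^-)]=E[\phi(H)\Lambda(\lambda)].
\]

At time $s$, let $M$ be the largest power of $2$ not exceeding $\sqrt{1+s}$. Bound $B$ by Lemma~\ref{flux} with $\kappa=(\rho'-\rho_c)/3$. Bound the last term of \eqref{dc} by \eqref{pw2} for $k\le M^2$ and by \eqref{pw3} for $k>M^2$. For $G_0$ large, the expectation of \eqref{dc} is then at most
\[
-\kappa E[p(0)\Lambda(\lambda)]+CG'h+CL\,E\Big[MD+\frac SM+\frac{\pi[1+k]}{M^2}+\sum_{m=1,2,4,\dots,M}\frac{F_m}m\Big].
\]
By \eqref{short}, the last term has integral at most $CL^5\cA(t)$ over $[0,t]$. Finally, $\nu[w\Lambda(u)]$ is nonnegative, and at time $0$ its mean is at most $(G(0)+2\rho')h(0)$ because $H_0\ge0$.
\end{proof}

\subsection{Large heights}
To reach a large height, the current must exceed its critical value, and this is costly by Lemma~\ref{hardy}(iii).

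\begin{proposition}\label{high}
Let $G(s)=G_1(1+s)^{1-\gamma}$, with $G_1$ a sufficiently large constant. Then
\[
\int_0^tE[|\theta|;\,H>G]\,ds\le CL^3\cA(t)(1+t)^{\gamma(b-1)}.
\]
\end{proposition}

\begin{proof}
Let $\ell(s)=(1+s)^\gamma$, $\varphi(y)=\sqrt{\ell^2+y^2}+y$ and $Q=\varphi'(H-G)$. Then $0\le Q\le2$, and $Q\ge1$ if $H>G$. Since $\varphi''\le2\varphi'/\ell$, the drift of $\varphi(H-G)$ is at most $Q(\theta+C/\ell-G')+\ell'$. For $G_1$ large,
\[
\theta+C/\ell-G'\le\theta-2/\ell\le-|\theta|+2\theta\one_{\{\theta>1/\ell\}}.
\]
Integrating and using \eqref{init}, we get
\[
\int_0^tE[|\theta|;\,H>G]\,ds\le C+\ell(t)+4\int_0^tE[\theta;\,\theta>1/\ell]\,ds.
\]
On a short interval $[s_1,s_2]$, take $m=\ell(s_2)$. If $\theta>1/\ell$, Lemma~\ref{hardy}(iii) gives $\theta\le m^{b-2}\theta^{b-1}\le Cm^{b-2}F_m$. By \eqref{short}, the interval contributes at most $CL^2m^{b-1}\cA(t)$.
\end{proof}

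\subsection{Proof of Theorem~\ref{entropy}}
Take $G$ as in Proposition~\ref{high}, with $G_1\ge\max(G_0,1)$. Bound $e_m$ by $\sigma_m\theta^2$ when $H\le G$, and by $|\theta|$ otherwise. Propositions~\ref{low} and~\ref{high} give
\[
\cE(t)\le C\cA(t)\big((1+t)^{\frac{1-\delta}2+\frac12-\gamma}+L^3(1+t)^{\gamma(b-1)}\big).
\]
By \eqref{exps}, there is $\epsilon_0>0$ such that
\begin{equation}\label{gain}
\cE(t)\le C\cA(t)(1+t)^{1/2-\epsilon_0}.
\end{equation}

Let $t$ be large and $m=\sqrt t/L^2$. Since $h$ is nonincreasing, Lemma~\ref{hardy}(ii) yields
\[
\frac t2h(t)\le CL\Big(\int_{t/2}^tEF_m\,ds+\cE(t)+\frac tm\Big).
\]
By Proposition~\ref{fisher} and \eqref{gain}, the integral is at most $C\cA(t)\big(L^2m^2t^{-1/2}+Lmt^{-\epsilon_0/2}+L\sqrt{\sigma_m}\big)$. Hence $\sqrt t\,h(t)\le C\cA(t)/L+CL^3$. Together with \eqref{gain}, this gives $\cA(t)\le\frac12\cA(t)+CL^3$ for all large $t$. We conclude that
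\begin{equation}\label{hbound}
\cA(t)\le CL^3,\qquad h(t)\le CL^3(1+t)^{-1/2},\qquad\cE(t)\le CL^3(1+t)^{1/2-\epsilon_0}.
\end{equation}

The configuration to the right of $x$ at time $t$ is determined by $\cG^x_t$ and the clocks to the right of $x$. These clocks are independent of $\cG^x_t$ and $\eta_t(x)$. By convexity, the conditional relative entropy of $\eta_t(x)$ given $\eta_t(x+1),\dots,\eta_t(n)$ is at most $h(t)$. The chain rule bounds the entropy in the theorem by $nh(t)$. \qed

\subsection{Cluster sizes up to logarithms}

\begin{lemma}\label{rough}
For $m\ge1$ we have $|E[X_t;\,X_t\le m]-\rho_c|\le C\sqrt{mh(t)}+Cm^{2-b}$. Moreover,
\[
\lim_{t\to\infty}E[X_t;\,X_t>\sqrt t\log^7t]=0.
\]
\end{lemma}

\begin{proof}
The first claim follows from $\nu[k|u-1|;\,k\le m]\le\big(2mS(\pi[k]+\rho_c)\big)^{1/2}$.

For the second, fix a large $t$ and let $G(s)=L^5\sqrt{1+s}$. By Proposition~\ref{low} and \eqref{hbound}, $\int_0^tE[\theta^2;\,H\le G]\,ds\le CL^9$. Write $H_s=\zeta(0)+N_s+\int_0^s\theta$, where $N$ is a martingale. Use Markov's inequality, and Doob's inequality on short intervals. With probability tending to one,
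\[
\int_0^t\theta^2\one_{\{H\le G\}}\,ds\le\frac{L^{10}}{16},\qquad\zeta(0)\le\frac{L^5}4,\qquad|N_s|\le\frac{G(s)}4\quad\text{for all }s\le t.
\]
On this event, $|H_s|\le\frac34G(s)$ for $s\le t$ up to and including the first time that $H$ exceeds $G$. So $H$ never exceeds $G$ on $[0,t]$, and $|J_t(0)-t|\le G(t)$.

Let $n=\lceil\sqrt t\,L^6\rceil$ and $Y=n^{-1}\sum_{x=1}^n\eta_t(x)$. By \eqref{cons} and the ergodicity of $\eta_0$, $Y\to\rho$ in probability. Since $Y\ge0$ and $EY=\rho$, the convergence also holds in mean. Thus $E[X_t;\,X_t>2\rho n]\le E[Y;\,Y>2\rho]\to0$.
\end{proof}

\section{Dynamics of the clusters}\label{clusters}

Fix a large time $T$ and set
\[
K=\sqrt T,\quad L=\log T,\quad T_0=T/L^{40},\quad\iota=\min(\epsilon_0/2,\delta/8),\quad\eps=K^{-\iota/5},\quad r=\eps^{10}K=K^{1-2\iota}.
\]
We write $\lesssim$ for an inequality that holds up to a factor $CL^C$. Call a site a \emph{cluster} if it holds more than $r$ particles. Let $\beta=\lambda^--1$ and $\tilde\beta=\beta\one_{\{X>r\}}$.

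\subsection{A priori bounds}

\begin{lemma}\label{apriori}
For $s\in[T_0,2T]$ we have $h(s)+P(X_s>r)\lesssim1/K$. Moreover,
\[
\int_{T_0}^{2T}E[\beta^2+X^{-2};\,X>r]\,ds\lesssim1/K.
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{hbound} and $\pi(k>r)\le2S+Cr^{1-b}$. By Proposition~\ref{fisher}, \eqref{hbound} and the choice of $\iota$,
\[
\int_{T_0}^{2T}E[F_r+e_r+r^{1-b}]\,ds\lesssim\frac{r^2}K+rK^{-\epsilon_0}+\sqrt{\sigma_r}+K^{1-2\epsilon_0}+Tr^{1-b}\lesssim\frac{r^2}K.
\]
For $k>r$ we have $w_r\ge r^2/4$ and $\omega_r\ge r^2/(4k^2)$. So Lemma~\ref{hardy}(i) gives
\[
r^2\pi[\theta^2+k^{-2};\,k>r]\le C(F_r+e_r+r^{1-b}).
\]
Finally, write $\beta=(\lambda^--\alpha(X))+(\alpha(X)-\lambda)+\theta$. The first difference is controlled by Lemma~\ref{balance}. For the second,
\[
\pi[(\alpha-\lambda)^2;\,k>r]\le C\nu[(\sqrt v-\sqrt\lambda\,\psi)^2;\,k>r]\le C(D+F_r/r^2).\qedhere
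\]
\end{proof}

\subsection{The input of a cluster}
Let $y_s$ be the nearest cluster to the left of the origin at time $s$, and let $X^*_s=\eta_s(y_s)$. For every $n\ge1$, clusters with no other cluster within distance $n$ on their left are more than $n$ apart. Hence
\begin{equation}\label{gap}
P(X_s>r,\ y_s<-n)\le1/n,
\end{equation}
and in particular $y_s$ is finite when $X_s>r$. The map from a cluster to its left neighbour is injective. Therefore, for nonnegative variables $\xi_x$ attached to the sites in a translation covariant way,
\begin{equation}\label{mt}
E[\xi_{y_s};\,X_s>r]\le E[\xi_0;\,X_s>r].
\end{equation}

The next result bounds the input of a cluster by the output of its left neighbour.

\begin{proposition}\label{input}
Let $\varphi:\N_0\to[0,1]$ vanish on $[0,\eps K]$, with $|\nabla\varphi|\le C/(\eps K)$ and $|\nabla\nabla\varphi|\le C/(\eps K)^2$. For $T_0\le t\le t'\le T$,
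\[
\int_t^{t'}E\Big[\varphi(X)\Big(\beta-\frac b{X^*}\Big)\Big]\,ds\lesssim\eps.
\]
\end{proposition}

\begin{proof}
Let $\Delta=\eps^4K^2$, $R=L^2\sqrt\Delta$, $r'=\eps^5K$ and $n=\lceil\eps^{-5}K\rceil$. We use Lemma~\ref{apriori} throughout. Note that it gives $\int_{T_0}^{2T}P(X>r)\,ds\lesssim K$.

\emph{Step 1: averaging in time.} In the filtration $\cH$, the drift of $\varphi(X)$ is bounded in absolute value by $C(\eps K)^{-1}|\tilde\beta|+C(\eps K)^{-2}\one_{\{X>r\}}$. The predictable quadratic variation of its martingale part grows at rate at most $C(\eps K)^{-2}\one_{\{X>r\}}$. Hence, for $0\le z\le\Delta$,
\[
\int_{T_0}^TE\big(\varphi(X_{s+z})-\varphi(X_s)\big)^2\,ds\lesssim\frac{\Delta K}{(\eps K)^2}+\frac{\Delta^2}{(\eps K)^2K}+\frac{\Delta^2K}{(\eps K)^4}\lesssim\eps^2K.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{step1}
\int_t^{t'}E[\varphi(X)\beta]\,ds-\int_t^{t'}E\Big[\frac{\varphi(X_s)}\Delta\int_s^{s+\Delta}\tilde\beta\Big]\,ds\lesssim\eps.
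\end{equation}
Here the two boundary intervals, of length at most $\Delta$, contribute $\lesssim\sqrt\Delta/K=\eps^2$.

\emph{Step 2: exceptional events.} Call an interval $I$ of at most $n$ sites \emph{irregular} if
\[
\Big|\sum_{x\in I}\eta(x)\one_{\{\eta(x)\le r\}}-\rho_c|I|\Big|>r'.
\]
Let $\mathcal B_s$ be the event that $X_s>r$ and at least one of the following occurs:
\begin{itemize}
\item[(a)] $y_s<-n$, or $X_s\le R$, or $X^*_s\le R$;
\item[(b)] for $x=0$ or $x=y_s$, $\eta_s(x)>R$ and the occupation of $x$ changes by more than $R/2$ at some time in $[s,s+\Delta]$;
\item[(c)] $y_s\ge-n$, and $(y_s,0)$ is irregular at time $s$ or at time $s+\Delta$.
\end{itemize}
We claim that
\begin{equation}\label{bad}
\int_{T_0}^TP(\mathcal B_s)\,ds\lesssim\eps^4K.
\end{equation}
By \eqref{gap} and \eqref{mt}, case (a) contributes at most $T/n+2\int P(r<X\le R)\,ds\lesssim\eps^5K+R^2/K$.

In case (b), \eqref{mt} reduces the problem to $x=0$. Until $X$ has moved by more than $R/2$, it exceeds $r$ and its drift is at most $|\tilde\beta|+C/R$ in absolute value. By Bernstein's inequality for martingales, a compensated current varies by more than $L\sqrt\Delta$ during $[s,s+\Delta]$ with probability at most $Ce^{-cL^2}$. Outside this event, (b) requires $\int_s^{s+\Delta}|\tilde\beta|\ge R/8$, and thus $\int_s^{s+\Delta}\tilde\beta^2\ge1$. So (b) contributes $\lesssim\Delta/K$.

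For (c), consider first the critical measure. The summands are bounded by $r$, their variance is at most $Cr^{1-\delta}$, and their mean is $\rho_c+O(r^{-\delta})$. Since $\iota\le\delta/8$, Bernstein's inequality shows that a given interval is irregular with probability at most $2e^{-cK^\iota}$. Let $N$ be the maximal number of disjoint irregular intervals in $[1,T]$. A union bound gives $\nu^{\otimes\Z}(N\ge j)\le(2Tne^{-cK^\iota})^j$, so $e^{cK^\iota N/2}$ has mean at most $2$. By the entropy inequality and Theorem~\ref{entropy}, the mean of $N$ at any time in $[T_0,2T]$ is $\lesssim K^{-\iota}T/K$. The gaps to the left of distinct clusters are disjoint. By translation invariance, (c) thus has probability $\lesssim K^{-1-\iota}$, and it contributes $\lesssim\eps^5K$. This proves \eqref{bad}.

\emph{Step 3: mass balance.} Suppose that $X_s>r$ and that $\mathcal B_s$ does not occur. Then $\tilde\beta=\beta$ on $[s,s+\Delta]$. The interval $(y_s,0)$ contains no cluster at time $s$, and it is regular at both times. Hence it loses at most $2r'$ particles between them, and
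\[
J_{s+\Delta}(-1)-J_s(-1)\le J_{s+\Delta}(y_s)-J_s(y_s)+2r'.
\]
Throughout $[s,s+\Delta]$, the jump rate at $y_s$ is at most $1+b/X^*_s+CR/(X^*_s)^2$. Therefore
\begin{equation}\label{massbal}
\frac1\Delta\int_s^{s+\Delta}\tilde\beta\le\frac b{X^*_s}+\frac{CR}{(X^*_s)^2}+\frac{2r'}\Delta+\frac{N'_s-N''_s}\Delta.
\end{equation}
Here $N'_s$ is the increment over $[s,s+\Delta]$ of $J(y_s)$, compensated in the full filtration. Likewise $N''_s$ is the increment of $J(-1)$, compensated in $\cH$.

Multiply \eqref{massbal} by $\varphi(X_s)\one_{\mathcal B_s^c}$, take expectations and integrate in $s$. By \eqref{mt}, the second term contributes $\lesssim R/K\lesssim\eps^2$. The third contributes $\lesssim r'K/\Delta=\eps$. Both $\varphi(X_s)N'_s$ and $\varphi(X_s)N''_s$ have mean zero, so in the last term $\mathcal B_s^c$ may be replaced by $\mathcal B_s$, with a change of sign. By Bernstein's inequality and \eqref{bad}, that term contributes $\lesssim\eps^4K/\sqrt\Delta=\eps^2$.

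Finally, by \eqref{bad} and the Cauchy--Schwarz inequality, the event $\mathcal B_s$ contributes $\lesssim\eps^2$ to the second integral in \eqref{step1}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Put $x=X/K$ and $x^*=X^*/K$. For $\tau\in[\tau_0,1]$, where $\tau_0=L^{-40}$, write $\langle Y\rangle_\tau=KE[Y;\,X>r]$, evaluated at time $\tau T$. By Lemma~\ref{apriori},
\begin{equation}\label{resc}
\langle x\rangle\le\rho,\qquad\langle1\rangle\lesssim1,\qquad\int_{\tau_0}^1\langle x^{-2}\rangle\,d\tau\lesssim1.
\end{equation}

Let $f$ be a smooth function that vanishes on $[0,\eps]$. Suppose that, for some $M>0$, $0\le f'\le M$, $|f''|\le CM/\eps$ and $|f'''|\le CM/\eps^2$. By Taylor's formula and \eqref{rates}, the drift of $f(X/K)$ is
\[
\frac{f'(x)}K\Big(\beta-\frac bX\Big)+\frac{f''(x)}{K^2}+O\Big(\frac{M(1+\eps K|\beta|)}{\eps^2K^3}\one_{\{X>r\}}\Big).
\]
Multiply by $K$ and integrate. The remainder contributes $\lesssim M/(\eps^2K)\le M\eps$. Proposition~\ref{input}, applied to $\varphi=f'(\cdot/K)/M$, now gives
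\begin{equation}\label{moment}
\langle f\rangle_{\tau'}-\langle f\rangle_\tau\le\int_\tau^{\tau'}\Big\langle f''(x)+bf'(x)\Big(\frac1{x^*}-\frac1x\Big)\Big\rangle+CL^CM\eps,\qquad\tau_0\le\tau\le\tau'\le1.
\end{equation}
We use this with two test functions. Fix a smooth nondecreasing $\xi$ with $\xi=0$ on $[0,1]$ and $\xi=1$ on $[2,\infty)$.

\smallskip
\emph{Small clusters.} Let $V=\langle x^{1/2}\rangle$ and $U=\langle x^{-3/2}\rangle$. Take $f(x)=x^{1/2}\xi(x/\eps)$, so that $M=C\eps^{-1/2}$. For $x\ge2\eps$, Young's inequality gives $f'(x)/x^*\le\frac16x^{-3/2}+\frac13(x^*)^{-3/2}$. For $x\le2\eps$ the same holds with $\frac16$ replaced by a constant. The integrand in \eqref{moment} is thus at most
\[
\Big\langle-\tfrac14x^{-3/2}+\tfrac b3\big((x^*)^{-3/2}-x^{-3/2}\big)+Cx^{-3/2}\one_{\{x\le2\eps\}}\Big\rangle.
\]
The middle term has nonpositive mean by \eqref{mt}. By \eqref{resc}, the last term has integral $\lesssim\eps^{1/2}$, and $|V-\langle f\rangle|\lesssim\eps^{1/2}$. For large $T$ we obtain
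\begin{equation}\label{lyap}
V(\tau')+\frac14\int_\tau^{\tau'}U\le V(\tau)+1.
\end{equation}

H\"older's inequality and $\langle x\rangle\le\rho$ give $V^5\le\rho^4U$. So, for $\tau\le1/2$, there is $\tau'\in[\tau,2\tau]$ with $V(\tau')^5\le C(V(\tau)+1)/\tau$. By \eqref{lyap}, $V(2\tau)\le V(\tau')+1$. The function $W(\tau)=1+\tau^{1/4}V(\tau)$ therefore satisfies
\[
W(2\tau)\le CW(\tau)^{1/5}.
\]
Also $W\le CL^C$, by \eqref{resc}. For $\tau\ge\tau_1:=L^{-20}$ we can iterate $\lfloor20\log_2L\rfloor$ times, and we get $W(\tau)\le C$. With \eqref{lyap}, this shows that
\begin{equation}\label{sharp}
V(\tau)+\int_\tau^1U\le C\tau^{-1/4},\qquad\tau_1\le\tau\le1.
\end{equation}
In particular,
\[
E[X_T;\,r<X_T\le aK]\le a^{1/2}V(1)\le Ca^{1/2}.
\]
Since $rh(T)\to0$, Lemma~\ref{rough} gives $E[X_T;\,X_T\le r]\to\rho_c$. This proves \eqref{lower}.

\smallskip
\emph{Large clusters.} Fix $A\ge1$, and define $f$ by $f(0)=0$ and $f'(x)=\xi(x/A)$. Note that $\langle\one_{\{x>A\}}\rangle\le\rho/A$. By H\"older's inequality and \eqref{mt},
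\[
\Big\langle f''(x)+\frac{bf'(x)}{x^*}\Big\rangle\le CA^{-2}+CA^{-1/3}U^{2/3}.
\]
By \eqref{sharp} and H\"older's inequality, $\int_\tau^{2\tau\wedge1}U^{2/3}\le C\tau^{1/6}$. Summing over dyadic intervals gives $\int_{\tau_1}^1U^{2/3}\le C$.

At time $t=\tau_1T$ we have $K\ge\sqrt t\log^7t$. So $\langle f\rangle_{\tau_1}\le E[X_t;\,X_t>K]\to0$, by Lemma~\ref{rough}. Now \eqref{moment} yields $\langle f\rangle_1\le CA^{-1/3}+o(1)$. Since $f(x)\ge x/2$ for $x\ge4A$, \eqref{upper} follows. \qed

\section{Inequalities for a single site}\label{static}

It remains to prove Lemmas~\ref{hardy} and~\ref{flux}.

\subsection{A Hardy inequality}
The point of the next inequality is that it is uniform in the tilt $z$.

\begin{lemma}\label{carl}
Let $m\ge1$ and $0\le z\le\sqrt{g(1)}$. If $\chi(0)=0$ and $\nu[w_m\chi^2]<\infty$, then
\[
\nu\big[\big(\omega_m+(z-1)^2w_m\big)\chi^2\big]\le C\nu\big[w_m(\chi^+-z\chi)^2\big].
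\]
\end{lemma}

\begin{proof}
Let $\mu(k)=(1+k)^{2-b}(1+k/m)^{-2}$. Both $\mu(k)$ and $\mu(k+1)$ are comparable to $\nu(k)w_m(k)$, uniformly in $m$. Put
\[
y_k=\sqrt{\mu(k)}\,\chi(k),\qquad\varrho_k=\sqrt{\frac{\mu(k+1)}{\mu(k)}}=\Big(\frac{k+1}{k+2}\Big)^{b/2-1}\frac{m+k}{m+k+1}.
\]
For $s\ge0$ we have $(y'-sy)^2\ge(1-s)(y'^2-sy^2)$, the difference being $s(y'-y)^2$. Hence
\[
\sum_{k\ge0}\mu(k+1)(\chi^+-z\chi)^2(k)=\sum_{k\ge0}(y_{k+1}-z\varrho_ky_k)^2\ge\sum_{k\ge1}\big\{(1-z\varrho_k)^2+z(\varrho_k-\varrho_{k-1})\big\}y_k^2.
\]
Now $c\le\varrho_k\le1$ and $1-\varrho_k\le C/(1+k)$. Since $b>2$, also $\varrho_k-\varrho_{k-1}\ge c/(1+k)^2$. Treating $z\le1/2$ and $z>1/2$ separately, we see that the expression in braces is at least $c((z-1)^2+(1+k)^{-2})$.
\end{proof}

\subsection{Proof of Lemma~\ref{hardy}}
(i) Let $\varsigma(k)=e^{-|\theta|k}$ and $\chi=\psi-\psi(0)\varsigma$. Then $|\varsigma^+-\sqrt\lambda\,\varsigma|\le2|\theta|\varsigma$, and
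\[
\theta^2\nu[w_m\varsigma^2]+\nu[\omega_m(1-\varsigma)^2]\le Ce_m.
\]
Indeed, both integrands are bounded by $\theta^2w_m$, and also by $C|\theta|(1+k)$. Apply Lemma~\ref{carl} to $\chi$ with $z=\sqrt\lambda$, and use the triangle inequality.

(ii) Let $\|\cdot\|$ be the norm of $L^2(\nu)$. Since $\|\psi\|=1$,
\begin{equation}\label{norm}
|1-\psi(0)|\le\|\psi-\psi(0)\|.
\end{equation}
With (i), this gives
\[
\|\psi-1\|^2\le4\|\psi-\psi(0)\|^2\le C\big(F_m+e_m+(\pi+\nu)(k>m)\big).
\]
For $k\le m$ use $\Lambda(u)\le C\log(2m)(\psi-1)^2$. For $k>m$ use $\Lambda(u)\le C(1+u)\log(k+2)\le C(1+u)k\log(2m)/m$.

(iii) Since $F_m$ is nondecreasing in $m$, we may take $m=\max(1,1/\theta)$. Then $\theta^2w_m\ge1/4$ for $k>m$, and $e_m+\nu(k>m)\le C\theta^{1+\delta}$. So (i) and \eqref{norm} give
\begin{equation}\label{nucl}
(1-\psi(0))^2\le C\big(F_m+\psi(0)^2\theta^{1+\delta}\big).
\end{equation}
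This implies the second claim. Since $\lambda>1$ and $\psi$ grows at most polynomially, we can telescope:
\[
\psi(0)=\sum_{k\ge0}\lambda^{-(k+1)/2}\big(\sqrt\lambda\,\psi(k)-\psi(k+1)\big).
\]
Therefore
\[
\psi(0)^2\le F_m\sum_{k\ge0}\frac{\lambda^{-k}}{\nu(k)w_m(k)}\le C\theta^{1-b}F_m.
\]
By \eqref{nucl}, $1\le C(F_m+\psi(0)^2)\le C\theta^{1-b}F_m$. \qed

\subsection{Proof of Lemma~\ref{flux}}
Let $c_q=\nu[\nabla q]=\nu[(g-1)q]$, so that $1-2\rho_c/G\le c_q\le1$. We can write
\begin{equation}\label{Bform}
B=\pi[(g-1)q]\log\lambda-\nu[(g-1)\Lambda(u)]-\Lambda_*(\lambda)\pi[q]-\theta c_q.
\end{equation}
For $\mu>0$ we have $\nu[(g-1)\Lambda(u)]=\nu[(g-1)\Lambda(u|\mu)]+\theta\log\mu$. Moreover, $u\varphi-\Lambda(u|\mu)\le\mu(e^\varphi-1)$, and $g(k)>1$ for $k\ge1$. Hence, for any function $\varphi$ that is bounded above and vanishes at $0$,
\begin{equation}\label{young}
\pi[(g-1)\varphi]-\nu[(g-1)\Lambda(u)]\le\nu(0)\Lambda(u(0)|\mu)-\theta\log\mu+\mu\,\nu[(g-1)(e^\varphi-1)].
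\end{equation}

\emph{The case $\lambda<1$.} By continuity we may assume that $\lambda>0$. Note that $\pi(0)\ge1-\lambda>0$. Let $Z(\lambda)=\nu[\lambda^k]$, and let $\varrho(\lambda)=\lambda Z'(\lambda)/Z(\lambda)$ be the density of the corresponding equilibrium. We have $q\le k$, and $1-\lambda^p\ge p|\theta|$ for $p\in[0,1]$. Since $\lambda^k$ and $\nabla q$ are both nonincreasing,
\[
\nu[(g-1)(\lambda^q-1)]=-\nu[\lambda^q(1-\lambda^{\nabla q})]\le-|\theta|\,\nu[\lambda^k\nabla q]\le-|\theta|Zc_q.
\]
Use \eqref{young} with $\varphi=q\log\lambda$ and $\mu=u(0)$. As $\log\mu-\mu Zc_q\le-1-\log(Zc_q)$ and $\Lambda_*(c_q)\le C/G^2$, we get
\begin{equation}\label{sub}
B\le-\Lambda_*(\lambda)\pi[q]-|\theta|\log Z(\lambda)+C/G^2.
\end{equation}
In particular $B\le C$.

The sequence $\nu$ is log-convex, by \eqref{rates}. Kaluza's theorem \cite{Kaluza} states that if $Z$ is the generating function of a positive log-convex sequence, then $1-Z(0)/Z$ has nonnegative Taylor coefficients. The same is then true of $\log(Z/Z(0))$, so $\varrho'$ is nondecreasing. By Chebyshev's integral inequality,
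\[
|\theta|\big(\varrho(\lambda)\log\lambda-\log Z(\lambda)\big)=(1-\lambda)\int_\lambda^1\varrho'(y)\log\frac1y\,dy\le(\rho_c-\varrho(\lambda))\Lambda(\lambda).
\]
Since $\Lambda(\lambda)+|\theta|\log\lambda=-\Lambda_*(\lambda)$, \eqref{sub} yields
\[
B\le\rho_c\Lambda(\lambda)+\Lambda_*(\lambda)\big(\varrho(\lambda)-\pi[q]\big)+C/G^2.
\]
For $\lambda$ below some $\lambda_0>0$, we have $\Lambda_*(\lambda)\varrho(\lambda)\le\kappa\Lambda(\lambda)$, and we are done. On $[\lambda_0,1]$ the ratio $\Lambda_*/\Lambda$ is bounded. If $F_1$ is bounded below by a constant, then $B\le CF_1$. It thus suffices to show that
\[
\liminf\big(\pi[q]-\varrho(\lambda)\big)\ge0
\]
along any sequence with $F_1\to0$ and $G\to\infty$.

Pass to a subsequence along which $\lambda$ converges and $\pi$ converges pointwise. Because $F_1\to0$, the limit of $\pi$ is a multiple of $\lambda^k\nu(k)$. Also $q(k)\to k$. If no mass is lost, the claim follows from Fatou's lemma and the continuity of $\varrho$. Otherwise $\pi[q]\to\infty$.

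\smallskip
\emph{The case $\lambda\ge1$.} Take $\varphi(0)=0$ and, for $k\ge1$,
\[
\varphi(k)=q(k)\Big(\log\lambda-\frac{\Lambda_*(\lambda)}{g(k)-1}\Big).
\]
Then $\varphi\le q\theta(1-c\theta k)\le C$ and $|\varphi|\le C(k\theta+k^2\theta^2)$. By \eqref{Bform} and \eqref{young},
\begin{equation}\label{super}
B\le\nu(0)\Lambda(u(0)|\mu)-\theta\log\mu+\mu\,\nu[(g-1)(e^\varphi-1)]-\theta c_q.
\end{equation}
The choice $\mu=1$ shows that $B\le C$. Let $\theta_0$ be a small constant depending on $\kappa$. If $\theta\ge\theta_0$, then $F_1\ge c$, by Lemma~\ref{hardy}(iii) and $F_m\le m^2F_1$. So we may assume that $\theta<\theta_0$.

We have
\[
\nu[(g-1)\varphi]=\theta c_q-\Lambda_*(\lambda)(c_q+\nu[q]),\qquad0\le(g-1)(e^\varphi-1-\varphi)\le C\theta^2k.
\]
Let $\theta\to0$ and $G\to\infty$. By dominated convergence and \eqref{ibp},
\[
\theta^{-2}\big(\nu[(g-1)(e^\varphi-1)]-\theta c_q\big)\to\tfrac12\nu[(g-1)k^2]-\tfrac12(1+\rho_c)=\tfrac12\rho_c.
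\]
Choose $\mu=\max(u(0),M^{-2})$, which is at most $1/\nu(0)$. For $\theta_0$ small and $G_0$ large, \eqref{super} becomes
\[
B\le M^{-2}+\theta\Lambda_*(\mu)+C\theta/G+\mu(\rho_c+\kappa/4)\Lambda(\lambda).
\]
Apply Young's inequality to $\theta/G$ and to $\theta^2|\mu-1|$, and use $(\mu-1)^2\le C\Lambda_*(\mu)$. This gives
\[
B\le(\rho_c+\kappa/2)\Lambda(\lambda)+C\theta\Lambda_*(\mu)+CG^{-2}+M^{-2}.
\]

It remains to bound $\theta\Lambda_*(\mu)$. We have $\Lambda_*(\mu)\le C(\psi(0)-1)^2$ if $\psi(0)\ge1/2$, and $\Lambda_*(\mu)\le2\log M$ otherwise. In both cases $\Lambda_*(\mu)\le C\log(2M)S$, which suffices when $\theta\le1/M$.

If $\theta>1/M$, let $m\le M$ be the power of $2$ with $1\le\theta m<2$, and apply Lemma~\ref{hardy}(iii). When $\psi(0)\ge1/2$, we get $\theta\Lambda_*(\mu)\le CF_m/m+C\theta^{2+\delta}$. The last term is absorbed in $\frac\kappa2\Lambda(\lambda)$ for $\theta_0$ small. When $\psi(0)<1/2$, we get $F_m\ge c$ for $\theta_0$ small, and so $\theta\Lambda_*(\mu)\le C\log(2M)F_m/m$. \qed

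\end{document}
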